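\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,slashed,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\epsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\uL}{\underline L}
\newcommand{\ua}{\underline\alpha}
\newcommand{\ha}{\hat\alpha}
\newcommand{\hs}{\hat\sigma}
\newcommand{\hua}{\hat{\underline\alpha}}
\newcommand{\sD}{\slashed D}
\newcommand{\sa}{\slashed a}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
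\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\pfstep}[1]{\vskip.5em\noindent{\bf #1.}}

\begin{document}

\title[]{Generic global regularity near the instanton for the energy critical hyperbolic Yang--Mills equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe, for all time and with no symmetry assumption, the evolution of small, smooth, localized perturbations of the instanton under the $4+1$ dimensional $SU(2)$ hyperbolic Yang--Mills equation. The Trichotomy Theorem states that the instanton either collapses in finite time, or expands forever at an almost linear rate, or keeps an almost constant size forever. An instanton which turns around after shrinking to an arbitrarily small scale never collapses later. The Generic Regularity Theorem states that the solution is global for an open and dense set of these data.

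The main step is a scale invariant regularity estimate inside a forward light cone. It shows that the radiation emitted during a near collapse, however concentrated, cannot cause a later singularity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns the long time dynamics of the energy critical hyperbolic Yang--Mills equation near its ground state, the instanton. Oh and Tataru \cite{OT4} proved that a finite energy solution which does not scatter must bubble off a soliton, in finite or in infinite time. Solutions near the instanton are topologically nontrivial and never scatter. For them, this dichotomy does not say whether the solution is global. Under $SO(4)$ equivariance it often is not, since Rapha\"el and Rodnianski \cite{RR} found an open set of data which blow up.

Our first goal is to follow every solution which starts near the instanton through its whole lifespan, without symmetry. This is the Trichotomy Theorem (Theorem~\ref{t:tri}). Our second goal is to show that, in contrast with the equivariant case, the typical solution is global. This is the Generic Regularity Theorem (Theorem~\ref{t:gen}).

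\subsection{The energy critical hyperbolic Yang--Mills equation}

\subsubsection{Connections and curvature}
We identify $su(2)$ with the imaginary quaternions and set $\la X,Y\ra=\Re(X\bar Y)$. A connection $A$ on Minkowski space $(\R^{1+4},\mathbf m)$ has covariant derivative $D=\partial+[A,\cdot]$ and curvature $F$. The equation and its divergence free energy-momentum tensor are
\begin{equation}\label{ym}
D^\mu F_{\mu\nu}=0,\qquad
T_{\mu\nu}=2\la F_{\mu\gamma},F_\nu{}^\gamma\ra-\tfrac12\mathbf m_{\mu\nu}\la F_{\gamma\delta},F^{\gamma\delta}\ra .
\end{equation}
We write $E_j=F_{0j}$ and $B_{jk}=F_{jk}$, so that the conserved energy is $\int|E|^2+|B|^2$.

\subsubsection{The instanton}
Identifying $\R^4$ with the quaternions, the instanton is
\[
Q=\frac{\Im(\bar x\,dx)}{1+|x|^2},\qquad F_Q=\frac{d\bar x\wedge dx}{(1+|x|^2)^2}.
\]
Its energy is $4\pi^2$. We orient $\R^4$ so that $F_Q$ is self-dual. The rotations generated by left multiplication are then anti-self-dual. We write $Q_{x,\lambda}$ for the instanton with center $x$ and scale $\lambda$.

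\subsubsection{Initial data and solutions}
Let $\mathcal X$ be the set of data $(A,E)=(Q+a,e)$ which obey the constraint $D^je_j=0$ and for which all the norms
\[
\|(a,e)\|_N=\|a\|_{L^4}+\|(\partial a,e)\|_{L^2}+\sum_{k=1}^N\|\la x\ra\partial^k(\partial a,e)\|_{L^2}
\]
are finite. These norms define the topology of $\mathcal X$. Each data set has a maximal solution in the temporal gauge. We work in the neighborhood
\[
\mathcal U=\{\|(a,e)\|_1<\eps_0\}\subset\mathcal X .
\]
By conservation of energy, solutions with data in $\mathcal U$ stay close to the family of instantons. We define the center $x(t)$ and the scale $\lambda(t)$ by minimizing $\||F(t)|-|F_{Q_{x,\lambda}}|\|_{L^2}$; see Lemma~\ref{l:close}.

\subsection{The main results}

\begin{theorem}[Trichotomy Theorem]\label{t:tri}
For each $0<\delta<\frac12$ there is $\eps_0>0$ such that every solution with data in $\mathcal U$ does exactly one of the following, forward in time.

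a) (Collapse) It blows up at a finite time $T$, and $(T-t)^{1+\delta}\ls\lambda(t)\ls T-t$ as $t\to T$.

b) (Expansion) It is global, and $t^{1-\delta}\ls\lambda(t)\ls t$ as $t\to\infty$.

c) (Rest) It is global, and $t^{-\delta}\ls\lambda(t)\ls t^{\delta}$ as $t\to\infty$.

The implicit constants depend on the solution. The data which lead to expansion form an open set.
\end{theorem}

\begin{theorem}[Generic Regularity Theorem]\label{t:gen}
If $\eps_0$ is small enough, there is an open and dense subset of $\mathcal U$ on which the solution is smooth and global in both time directions. More precisely, every data set in $\mathcal U$ which leads to collapse is a limit in $\mathcal X$ of data which lead to expansion.
\end{theorem}

In the language of \cite{OT4}, generic solutions near the instanton bubble in infinite time. Collapse does occur: $\mathcal U$ contains a relatively open set of equivariant data which blow up (Remark~\ref{r:equiv}).

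The picture behind both theorems is the following. The scale and the orientation of the instanton form a quaternion $z$ with $|z|=\lambda$, and to leading order $z$ moves on a straight line. A typical line misses the origin, so a shrinking instanton turns around. However, it may come arbitrarily close to the origin, and on the way it emits radiation at every scale down to its smallest one. This radiation forms a thin shell on which subcritical norms are arbitrarily large. Moreover, we have no lower bound for the kinetic energy of the expanding instanton in terms of the energy of the radiation. To exclude a second collapse we must therefore show that the radiation is smooth at the self-similar scale inside the shell, and that the force it exerts is proportional to $\lambda$.

\begin{remark}
The neighborhood $\mathcal U$ is defined by a weighted $H^2$ norm, not by the energy norm, and we do not compute the logarithmic corrections to $\lambda(t)$. It is natural to conjecture that global regularity is generic at all energies. We do not prove this.
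\end{remark}

\subsection{A brief history and broader context}

{\em 1. The energy space theory.} Small energy solutions are global by Krieger and Tataru \cite{KT}. The local theory in all topological classes, the threshold theorem and the bubbling dichotomy are due to Oh and Tataru \cite{OT3,OT4}.

\medskip
{\em 2. Equivariant dynamics.} The collapse of an instanton was predicted by Bizo\'n, Ovchinnikov and Sigal \cite{BOS}. Blow-up solutions were constructed by Krieger, Schlag and Tataru \cite{KST} and by Rapha\"el and Rodnianski \cite{RR}, and global nonscattering solutions by Pillai \cite{Pi}. Equivariant soliton resolution is due to Jendrej and Lawrie \cite{JL}. Without symmetry, we know of no earlier open set of global solutions in a nontrivial topological class.

\medskip
{\em 3. Geodesic motion and rotation.} The approximation of slow solitons by geodesics goes back to Manton \cite{Ma}, and was justified for monopoles, on long finite intervals, by Stuart \cite{St}. It is well known in physics that, within this approximation, angular momentum keeps an instanton from shrinking to zero size; see \cite{PZ}. Instability of blow-up by rotation has been predicted for Schr\"odinger maps, the Landau--Lifshitz flow and wave maps \cite{MRR,BW,Ki}, and was proved for special Chern--Simons--Schr\"odinger solutions by Kim and Kwon \cite{KK}. In the other direction, Krieger, Miao and Schlag \cite{KMS} proved that certain wave map singularities of finite regularity are stable without symmetry.

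\medskip
{\em 4. Methods.} Our use of the anti-self-dual curvature, together with a Morawetz estimate for it, is a covariant form of the conjugation argument of Rodnianski and Sterbenz \cite{RS}. Section~\ref{s:cone} uses Lie derivatives and null components as in Christodoulou and Klainerman \cite{CK}, and the multiplier $rL$ of Dafermos and Rodnianski \cite{DR}. The three annulus argument in the appendix follows Simon \cite{Si}.

\subsection{Notation, conventions and preliminaries}

\subsubsection*{Parameters}
We take $\eps_0\ll\eps\ll1$ and set $\eta=\eps^{1/8}$. All other parameters are fixed before $\eps$. The symbol $o(1)$ denotes a quantity which tends to zero with $\eps$, uniformly in time and in the solution. We write $X\ls Y$ for $X\le CY$. A constant coefficient bilinear expression is denoted by $X*Y$.

\subsubsection*{Norms}
Spatial coordinates centered on the instanton are called $y$. The ball of radius $R$ is $B_R$, and $\chi_R$ is a radial cutoff which equals $1$ on $B_R$ and vanishes outside $B_{2R}$. In units where $\lambda\sim1$, we set $\cA_1=B_2$ and $\cA_r=B_{2r}\setminus B_r$ for dyadic $r\ge2$. With $D$ denoting all five covariant derivatives, let
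\begin{gather*}
\|\psi\|_{H^1(\mathcal O)}=\|D\psi\|_{L^2(\mathcal O)}+\||y|^{-1}\psi\|_{L^2(\mathcal O)},\\
\|\psi\|_{LE}=\sup_r r^{-1/2}\|\psi\|_{L^2H^1(\cA_r)},\qquad
\|G\|_{LE^*}=\sum_r r^{1/2}\|G\|_{L^2L^2(\cA_r)} .
\end{gather*}
Since $|\partial|\psi||\le|D\psi|$, the Sobolev and Hardy inequalities hold for every connection.

\subsection{Structure of the present paper}

\emph{Section~\ref{s:asd}} collects known results and shows how the anti-self-dual curvature controls the solution. \emph{Section~\ref{s:geo}} derives the motion of the instanton, and \emph{Section~\ref{s:led}} proves local energy decay. \emph{Section~\ref{s:cone}} contains the estimate inside a forward cone. \emph{Section~\ref{s:tri}} analyzes a shrinking instanton and proves Theorem~\ref{t:tri}. \emph{Section~\ref{s:lin}} studies the linearized flow along a collapse, and \emph{Section~\ref{s:gen}} proves Theorem~\ref{t:gen}. \emph{Appendix~\ref{s:app}} proves two elliptic lemmas.

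\section{The anti-self-dual curvature}\label{s:asd}

\subsection{Known results}
Let $d$ be the covariant exterior derivative on $\R^4$, let $d^\pm$ be its self-dual and anti-self-dual parts, and set $\cD=(d^*,\sqrt2\,d^-)$ on $1$-forms. The Weitzenb\"ock formulas are
\begin{equation}\label{weitz}
\cD^*\cD=-D^jD_j+B^+*\,\cdot\,,\qquad \cD\cD^*=-D^jD_j+B^-*\,\cdot\, .
\end{equation}
We use the following facts.
\begin{enumerate}
\item A solution can be continued, and keeps its regularity, for a time $r$ if every ball of radius $r$ carries at most a small universal amount of energy \cite[Theorem~1.22]{OT3}. In the temporal gauge, \eqref{ym} is a semilinear symmetric hyperbolic system for $(A,E,B)$. So on compact intervals of existence the solution stays in $\mathcal X$ and depends smoothly on the data.
\item A connection with small $L^2$ curvature on a ball or a spherical shell has a Coulomb gauge in which it is small in $H^1$ \cite{U1,U2}.
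\item A nonflat self-dual connection on $\R^4$ with energy at most $4\pi^2$ is gauge equivalent to some $Q_{x,\lambda}$ \cite{U2,AHS}. The $L^2$ kernel of $\cD$ at $Q_{y_0,\lambda}$ has dimension $8$ \cite{BCGW}. It consists of the forms $\iota_YF_Q$ with
\begin{equation}\label{Y}
Y=w+q(y-y_0),\qquad w,q\in\mathbb H .
\end{equation}
\end{enumerate}
From now on $F_Q$ is the curvature of the nearest instanton. For data in $\mathcal U$, the energy equals $4\pi^2+\|E\|_{L^2}^2+2\|B^-\|_{L^2}^2$. Hence $\|E\|_{L^2}+\|B^-\|_{L^2}\ls\eps_0$ at all times.

\begin{lemma}\label{l:close}
If $\eps_0$ is small in terms of $\eps$, then $x(t),\lambda(t)$ are well defined, and continuous in $t$ and in the data. Moreover $\||F|-|F_Q|\|_{L^2}\le\eps$, and after rescaling to $\lambda=1$ there is a gauge on the ball of radius $1/\eps$ about $x(t)$ in which $A$ is $\eps$-close to the instanton in $H^1$.
\end{lemma}

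The proof is in the appendix. In particular the solution exists as long as $\lambda$ is bounded below, and
\begin{equation}\label{tail}
\|F\|_{L^2(|x-x(t)|\ge r)}\ls\eps+(\lambda/r)^2 .
\end{equation}

\subsection{Frames}
The velocity of the instanton may be much larger than $|\lambda'|$, so we split the curvature in a comoving frame. A \emph{frame} is a time-like line with unit tangent $V=\partial_t+O(\eps)$, together with orthonormal rest coordinates $y$ which vanish on the line. From now on $E=\iota_VF$, $B=F|_{V^\perp}$, and
\[
\phi=B^- .
\]
We still have $\|E\|_{L^2}+\|\phi\|_{L^2}\ls\eps$. The Yang--Mills and Bianchi equations give
\begin{equation}\label{first}
D_VE=-2d^*\phi,\quad D_V\phi=d^-E,\quad d^*E=0,\quad D_VB^+=d^+E,\quad dB^+=-d\phi .
\end{equation}
With $\Box=D^\mu D_\mu$ acting on each component, \eqref{weitz} yields
\begin{equation}\label{wave}
\Box\phi=E*E+\phi*\phi,\qquad \Box F=F*F .
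\end{equation}
The large field $B^+$ does not appear on the right of the first equation.

We keep the original time slices, and use $(t,y)$ as coordinates. Then $\partial_t$ equals $V$ up to a constant factor $1+O(\eps^2)$, which we suppress. The derivatives tangent to the slices are $\bar D_j=D_j+O(\eps)D_V$. A bar will always refer to them. The $y$ coordinate of $x(t)$ is $y_0(t)$.

\subsection{Elliptic and exterior estimates}
Fix a time and a frame, and choose units in which $\frac14\le\lambda\le4$. Assume $|y_0|\le1$. Let $R_0$ be a large universal constant and let $R_*\gtrsim1/\eps$. Define
\[
p=\|E\|_{L^2(B_{R_0})},\qquad
g(r)=\sum_{r'\le4R_*}\min\Big(\frac r{r'},\frac{r'}r\Big)^{1/2}\|\phi\|_{H^1(\cA_{r'})}+\eps\,r^{1/2}R_*^{-3/2}.
\]
In the gauge of Lemma~\ref{l:close}, let $-\iota_YF_Q$ be the $L^2(B_{R_0})$ projection of $E$ on the forms \eqref{Y}. This defines $w(t)$ and $q(t)$.

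\begin{lemma}\label{l:ell}
For $r\le R_*$ we have
\begin{equation}\label{ell1}
\|E\|_{H^1(\cA_r)}\ls p\,r^{-7/4}+g(r),\qquad
\|B\|_{H^1(\cA_r)}\ls r^{-11/4}+p\,r^{-7/4}+g(r).
\end{equation}
For each fixed large $R$,
\begin{equation}\label{ell2}
\|B-F_Q\|_{H^1(B_{4R})}\le o(1)+C_Rg(1),\qquad
\|E+\iota_YF_Q\|_{H^1(B_{4R})}\le R^{-3}p+C_Rg(1).
\end{equation}
On an annulus of size $r$ with small energy, $\|DF\|_{L^2}$ is bounded by $\|D\phi\|_{L^2}+r^{-1}\|F\|_{L^2}$ on a slightly larger annulus.
\end{lemma}

The proof is also in the appendix. Away from the instanton we use the following simple fact.

\begin{lemma}\label{l:ext}
Let $m=\|DF\|_{L^2}+r^{-1}\|F\|_{L^2}$ on $\{r/2\le|x-x_0|\le4r\}$ at time $t_0$, and suppose $rm\ll1$. Then the same norm on $\{r\le|x-x_0|\le2r\}$ is $O(m)$ for $0\le t-t_0\le r/2$.
\end{lemma}

\begin{proof}
On the domain of dependence, the energy inequality for $\Box F=F*F$ and the Sobolev inequality give $\frac{d}{dt}m\ls m/r+m^2$.
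\end{proof}

\section{Geodesic motion}\label{s:geo}

We follow the solution in steps, during each of which the scale changes by a bounded factor.

\begin{definition}\label{d:step}
Fix a time $t_0$, a frame, and a length $\rho$. Use units in which $\lambda(t_0)=1$, and assume that $\beta=1/\rho\ls\eps$. Set
\[
n(t)=\eta\beta+\sum_{r\le\rho}(\rho/r)^{1/8}\|\phi(t)\|_{H^1(\cA_r)} .
\]
A time is \emph{good} if $n(t)\ls\eta\beta$. These data define a \emph{step} if $t_0$ is good and
\[
y_0(t_0)=o(1),\qquad w(t_0)=o(\beta),\qquad |q(t_0)|\rho\le\tfrac15 .
\]
The step is \emph{controlled} on $[t_0,t_1]\subset[t_0,t_0+\rho]$, with outer radius $R_*\ge2\rho$, if on this interval
\begin{equation}\label{control}
\|\phi\|_{L^\infty H^1(B_{8R_*})}+\|\phi\|_{LE(B_{8R_*})}\ls\eta\beta .
\end{equation}
\end{definition}

On a controlled step set $N=\|\phi\|_{L^\infty H^1(B_{8R_*})}+\eps/R_*$. Directly from the definitions,
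\begin{equation}\label{nbounds}
\|g\|_{\ell^2}\ls N\ls\eta\beta,\quad
g(r)\ls n\,(r/\rho)^{1/8}\ \ (r\le2\rho),\quad
n\ls\eta\beta^{7/8},\quad \int n^2dt\ls\eta^2\beta .
\end{equation}
No relation between $\eta$ and $\beta$ is assumed, so the radiation may carry far more energy than the motion of the instanton.

\begin{proposition}\label{p:geo}
On a controlled step with $t_0=0$ and $q(0)=q_0$,
\begin{equation}\label{geo1}
\lambda(t)=|1+q_0t|+o(1),\qquad y_0(t)=o(1),\qquad p\ls\beta+n\ls\beta^{7/8}.
\end{equation}
At good times,
\begin{equation}\label{geo2}
w(t)=o(\beta),\qquad q(t)=q_0(1+q_0t)^{-1}+o(\beta).
\end{equation}
If the step is controlled for its whole length, then at some time in $[\rho/2,\rho]$ we can start a new step, of any length $\rho'\sim\rho$ with $|q|\rho'\le\frac15$. The new frame differs from the old one by a translation of size $o(1)$ and a boost of size $o(\beta)$. It may also be used on the old step, where the two versions of $\phi$ differ by $O(\beta^{15/8})$ in $L^\infty H^1$ and by $O(\beta^{11/8})$ in $LE$.
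\end{proposition}

When $|q|\rho\sim1$, the variable $\zeta=1/q$ is convenient. It simply increases by the elapsed time, up to an error $o(\rho)$.

\begin{proof}
By continuity we may assume $\frac14\le\lambda\le4$ and $|y_0|\le1$.

\pfstep{Step 1: The model}
The momentum density and the stress are
\[
\Pi_k=-2\la B_{kj},E_j\ra,\qquad T_{jk}=\delta_{jk}|E|^2-2\la E_j,E_k\ra+(B^+*\phi)_{jk},
\]
where the last tensor is traceless. They obey $\partial_tT_{00}+\partial_k\Pi_k=0$ and $\partial_t\Pi_k+\partial_jT_{jk}=0$. Formally, for $Y'=w'+q'y$,
\begin{equation}\label{laws}
\frac d{dt}\int\psi\,T_{00}=\int\partial\psi\cdot\Pi\quad(\psi=y_j,\,|y|^2),\qquad
\frac d{dt}\int Y'\cdot\Pi=2\Re q'\int|E|^2 .
\end{equation}
If $B=F_Q$ and $E=-\iota_YF_Q$, then $\Pi=|F_Q|^2Y$ and $|E|^2=\frac12|Y|^2|F_Q|^2$. Also $\int|y-y_0|^2|F_Q|^2=8\pi^2\lambda^2$. With $T_{00}$ replaced by $|F_Q|^2$, the identities \eqref{laws} become
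\begin{equation}\label{model}
\dot y_0=w,\qquad\dot w=0,\qquad\dot\lambda=\lambda\Re q,\qquad\dot q=-q^2 .
\end{equation}
We show that \eqref{laws}, truncated by $\chi_R$, is a small perturbation of \eqref{model}.

By \eqref{ell2}, the truncated moments of $T_{00}$ agree with those of the instanton up to $O(R^{-1})+o(1)$. Their time derivatives, and the truncated momenta, agree with the model values up to $O(R^{-1}p+C_Rn)$. The tilt of the slices adds $O(\eps)\Pi$ and $O(\eps)T_{jk}$ to the densities, which is within these errors. In the momentum law, the cutoff produces terms quadratic in $E$, of size $O(R^{-3/2}p^2+C_Rn^2)$ by \eqref{ell1}. It also produces one term $\la\phi,f\ra_{L^2}$, where $f$ is a bounded multiple of $B^+$ supported in $|y|\sim R$. This term may be as large as $\eta\beta$, whereas we can only afford $o(\beta^2)$.

\pfstep{Step 2: A normal form}
Let $\xi$ solve $-\bar D^j\bar D_j\xi=f$ in $B_{2\rho}$ with zero boundary values. By \eqref{ell2}, $\|f\|_{L^4}\ls R^{-3}$. Kato's inequality bounds $|\xi|$ by the Newtonian potential of $|f|$. Together with Caccioppoli's inequality, this gives
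\[
|\xi|\ls(R+|y|)^{-2},\qquad\|\bar D\xi\|_{L^2(\cA_r)}\ls C_Rr^{-1}.
\]
By \eqref{wave}, $-\bar D^j\bar D_j\phi=-D_V\phi_1+O(|E|^2+|\phi|^2)$, where $\phi_1$ is a linear combination of first derivatives of $\phi$. With $\chi=\chi_{\rho/2}$ we obtain
\[
\la\phi,f\ra=-\frac d{dt}\la\phi_1,\chi\xi\ra+\la\phi_1,\chi D_V\xi\ra+O\Big(\int(|E|^2+|\phi|^2)\chi|\xi|\Big)+O(\beta n).
\]
Here $|\la\phi_1,\chi\xi\ra|\ls n$. The integral is $O(R^{-2}p^2+n^2)$ by \eqref{ell1} and \eqref{nbounds}.

For the remaining term, $D_V\xi$ solves the same Dirichlet problem with source
\[
k=D_Vf+O(|E||\bar D\xi|+|DE||\xi|).
\]
Since $D_VB^+=d^+E$, we have $\|k\|_{L^{4/3}(\cA_r)}\ls C_Rr^{-1}(pr^{-7/4}+g(r))$. The Newtonian potential of $\chi|\phi_1|$ has $L^4(\cA_r)$ norm $O(rn)$. Summing over $r$, we find $|\la\phi_1,\chi D_V\xi\ra|\ls C_Rn(p+n)$.

\pfstep{Step 3: Conclusion}
Correct each momentum by $\la\phi_1,\chi\xi\ra=O(n)$. The corrected momenta then obey the model equations with error
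\[
O\big(R^{-1}p^2+C_Rn(\beta+p+n)\big).
\]
By \eqref{ell2}, $p$ is bounded by the corrected momenta plus $O(n)$. By \eqref{nbounds}, $\int n\,dt\ls\eta$ and $\int n^2dt\ls\eta^2\beta$. The solution of \eqref{model} with $w=0$ has $q=q_0(1+q_0t)^{-1}$ and $\lambda=|1+q_0t|$. Gronwall's inequality on the interval of length $1/\beta$ shows that $(y_0,\lambda)$, and the corrected momenta divided by $\beta$, stay within $O(R^{-1})+o(1)$ of it. As $R$ is arbitrary, \eqref{geo1} and \eqref{geo2} follow.

By \eqref{nbounds} there is a good time in $[\rho/2,\rho]$. At that time we recenter the frame at $y_0$ and boost it by $w$. A boost of size $b$ changes $E$ by $O(b)F$, and changes $\phi$ by $O(b)(E,\phi)+O(b^2)B$. The stated bounds follow from \eqref{ell1} and from $\|\cdot\|_{LE}\ls\rho^{1/2}\|\cdot\|_{L^\infty H^1}$. Finally, the new frame again has velocity $O(\eps)$. Indeed, the electric field near the instanton is $O(\eps)$ in $L^2$ both in this frame and in the original one.
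\end{proof}

\section{Local energy decay}\label{s:led}

\begin{proposition}\label{p:led}
On a controlled step, let $\psi$ be supported in $B_{R_*}$ and satisfy $\Box\psi=G_1+G_2$. Then, with a universal constant,
\begin{equation}\label{led}
\|\psi\|_{L^\infty H^1}+\|\psi\|_{LE}\ls\|\psi(t_0)\|_{H^1}+\|G_1\|_{L^1L^2}+\|G_2\|_{LE^*}.
\end{equation}
For the static connection $Q$, the estimate holds on all of $\R^{1+4}$.
\end{proposition}

\begin{proof}
Let $r=|y|$ and $\Psi=r^{3/2}\psi$, and let $\sD$ be the angular derivative. Then
\[
-D_V^2\Psi+D_r^2\Psi+\sD\cdot\sD\Psi-\tfrac34r^{-2}\Psi=r^{3/2}\Box\psi .
\]
Multiply by $(4D_V+f(r)D_r)\Psi$, where $0\le f\le1$, and integrate between two slices. The boundary terms are comparable to $\|\psi\|_{H^1}^2$. The bulk density, with respect to $dt\,dr\,d\omega$, is
\[
\frac{f'}2\big(|D_V\Psi|^2+|D_r\Psi|^2\big)+\Big(\frac fr-\frac{f'}2\Big)\Big(|\sD\Psi|^2+\frac{3|\Psi|^2}{4r^2}\Big)
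\pm f\la[B_{ra},\Psi],D_a\Psi\ra+O(|E||\Psi||D\Psi|).
\]
For the instanton centered at $0$, $B_{ra}=2\lambda^2(\lambda^2+r^2)^{-2}q_a$, where $q_1,q_2,q_3$ is an orthonormal basis of $su(2)$. As $\sum_a|[q_a,\Psi]|^2=8|\Psi|^2$ and $4\lambda^2r^2\le(\lambda^2+r^2)^2$, we get
\[
\Big(\sum_a|[B_{ra},\Psi]|^2\Big)^{1/2}\le\sqrt2\,r^{-2}|\Psi| .
\]
The quadratic form $X^2-\sqrt2XY+\frac34Y^2$ is positive definite. Thus the choice $f=1$ controls the integral of $r^{-1}(|\sD\Psi|^2+r^{-2}|\Psi|^2)$. This in turn bounds the curvature term for $f=r/(r+r_1)$, and that choice controls the remaining derivatives on $\cA_{r_1}$.

For our connection there is an additional error $\iint k|\psi||D\psi|$. By Lemma~\ref{l:ell} and \eqref{geo1}, $\|k\|_{L^4(\cA_r)}\le o(1)r^{-3/2}+Cg(r)$. The error is therefore at most $o(1)\|\psi\|_{LE}^2+C\rho N\|\psi\|_{L^\infty H^1}^2$, and it can be absorbed.
\end{proof}

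Let $\bar p$ be the supremum of $p$ over the step. Splitting the bound \eqref{ell1} for $E$ into its two terms, we have on $B_{R_*}$
\begin{align}
\|E*E+\phi*\phi\|_{L^1L^2+LE^*}&\ls\bar p^2\rho^{1/2}+\rho N^2\ls\eta^2\beta,\label{source}\\
\iint|E||\psi||D\psi|&\ls\bar p\,\|\psi\|_{LE}^2+\rho N\|\psi\|_{L^\infty H^1}^2 .\label{Eterm}
\end{align}
In \eqref{source} we used $\bar p\ls\beta^{7/8}$ and $\beta^{1/4}\ls\eta^2$.

\section{Regularity inside a forward cone}\label{s:cone}

Place the vertex of a cone at the origin, and write $r=|x|$, $u=t-r$, $v=t+r$. Fix $K=10^6$ and a constant $\kappa\ll1/K$. The solution is in the \emph{slow regime}, starting at $t_0>0$, if $\lambda(t_0)+|x(t_0)|\ls\eps t_0$ and time is covered by consecutive steps with starting times $t_k$ and lengths $\rho_k=t_k/(10K)$. This requires $|q(t_k)|t_k\le2K$. In one step $\lambda$ and $x(t)$ change by $O(\eps\rho_k)+o(\lambda)$. Hence $\lambda+|x(t)|\ls\eps t$ persists.

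\begin{proposition}\label{p:cone}
a) Suppose that a slow regime starts at $t_0$, and that at this time
\begin{equation}\label{conedata}
\|\phi\|_{H^1(r\le t_0)}\ls\frac{\eta^{3/2}}{t_0},\qquad
\|F\|_{H^1(R\le r\le2R)}\ls\frac{\eta^{3/2}}R\quad\text{for }R\ge\kappa t_0/2 .
\end{equation}
Then the regime can be continued as long as $|q(t_k)|t_k\le2K$. All its steps are controlled, and
\begin{equation}\label{coneout}
\|\phi(t)\|_{H^1(r\le0.9t)}+\|F(t)\|_{H^1(\kappa t\le r\le0.9t)}\ls\eta^{3/2}/t .
\end{equation}

b) Suppose that the regime in (a) has been followed up to a time $t^\flat$. Let $(t_b,x_b)$ be a second vertex with $|t_b-t^\flat|\le t^\flat/1000$ and $|x_b|\ls\eps t^\flat$. Consider a slow regime relative to this vertex, starting within time $t^\flat/1000$ of it. Then the conclusions of (a) hold for this regime, with \eqref{conedata} assumed only for $|x-x_b|\le t^\flat/4$.
\end{proposition}

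Part (b) is needed because the shell issued from the first vertex is rough when viewed from the second one.

\begin{proof}
Constants may depend on $\kappa$ unless we say otherwise.

\pfstep{Step 1: The bootstrap}
Let $L=\partial_t+\partial_r$ and $\uL=\partial_t-\partial_r$, and let $e_a$ be an orthonormal frame on the spheres. We use the null components
\[
\alpha=F(L,e_a),\qquad\sigma=\big(\tfrac12F(L,\uL),\,F(e_a,e_b)\big),\qquad\ua=F(\uL,e_a).
\]
Let $Z$ range over the scaling field $S=\frac12(vL+u\uL)$ and the rotations $\kappa^{-1}\Omega_{jk}$. Put $a=\iota_ZF$, and let $G=G_Z$ be the covariant Lie derivative of $F$ along $Z$. Then
\begin{equation}\label{G}
G_{\mu\nu}=D_\mu a_\nu-D_\nu a_\mu,\qquad D^\mu G_{\mu\nu}=-[a^\mu,F_{\mu\nu}],\qquad D\wedge G=[F\wedge a].
\end{equation}
Set $\ha=|\alpha|+\sum_Z|\alpha(G_Z)|$, and define $\hs$ and $\hua$ in the same way. Up to a given final time, let
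\begin{multline*}
\cN^2=\sup_M\frac1M\Big(\sup_t\int_{\Sigma_t}r(\ha^2+\hs^2)+\kappa|u|\hua^2\\
+\sup_u\int_{C_u}r\ha^2+\kappa|u|\hs^2+\iint\ha^2+\hs^2\Big).
\end{multline*}
Here $\Sigma_t$ and $C_u$ are the level sets of $t$ and $u$, and all integrals are restricted to $\{r\ge2\kappa t,\ M\le v\le2M\}$. Let $\cI$ be the supremum, over the steps, of $t_k$ times the $L^\infty H^1\cap LE$ norm of $\phi$ on $\{r\le\rho_k/10\}$.

We assume $\cN+\cI\le\eta$ and prove
\begin{align}
\cI&\le C\cN+C\kappa^{1/2}\cI+C_\kappa\eta^{3/2},\label{loop1}\\
\cN&\le C\kappa^{1/2}\cI+C_\kappa\eta^{3/2},\label{loop2}
\end{align}
with $C$ independent of $\kappa$. For small $\kappa$ this gives $\cN+\cI\ls\eta^{3/2}$, which closes the bootstrap.

\pfstep{Step 2: Derivatives of the null components}
In $\{r\ge\kappa t,\ v\sim M\}$ rescale so that $M=1$. The angular and $S$ derivatives of each component are bounded by its hatted version. The Yang--Mills and Bianchi equations give
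\begin{equation}\label{null1}
|D_L\sigma|\ls\ha+|\sigma|,\qquad|D_L\ua|+|D_{\uL}\alpha|\ls\hs+|F|,\qquad|D_{\uL}\sigma|\ls\hua+|\sigma| .
\end{equation}
Combining these with the $S$ derivative, we get
\begin{equation}\label{null2}
|D_L\alpha|\ls\ha+|u|(\hs+|F|),\qquad|u||D_{\uL}\ua|\ls\hua+\hs+|F| .
\end{equation}
So $\cN$ controls all of $DF$ where $|u|\sim1$. With Lemma~\ref{l:ell}, this shows that the steps are controlled, with $R_*=4\rho_k$, and that the improved bootstrap bound implies \eqref{coneout}. Since $|\sD|\ls t^{-1}|\kappa^{-1}\Omega|$ for $r\ge\kappa t$, the same equations give, in the original units,
\begin{equation}\label{DL}
t|D_LF|\le C(\ha+\hs)+C_\kappa|F|\qquad(\kappa t\le r\le t),
\end{equation}
with $C$ independent of $\kappa$. Finally, \eqref{tail} and the energy identity with a cutoff yield
\begin{equation}\label{low}
\|F\|_{L^2(\Sigma_t)}+\|(\alpha,\sigma)\|_{L^2(C_u)}\ls\eps\qquad\text{in }\{r\ge\kappa t/2,\ v\sim M\}.
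\end{equation}

\pfstep{Step 3: The interior}
Use the frame of the $k$-th step on this step and on the previous one. Let $\theta(u)$ vanish for $u\le t_{k-1}$ and equal $1$ for $u\ge t_k-\rho_k/10$. (For $k=0$ put $t_{-1}=t_0-\rho_0$, start at $t_0$, and use \eqref{conedata}.) Then $\theta\phi$ is supported in $B_{R_*}$, and
\[
\Box(\theta\phi)=\theta\Box\phi-\theta'\big(2D_L\phi+3\phi/r\big).
\]
We apply Proposition~\ref{p:led}. The first source is bounded by \eqref{source}. The $L^1L^2$ norm of the second is at most $C\rho_k^{-1/2}\||D_L\phi|+|\phi|/r\|_{L^2L^2}$. On $r\ge2\kappa t$ this is at most $(C\cN+C_\kappa\eps)/t_k$, by \eqref{DL}. On $r\le2\kappa t$ the $LE$ norm bounds it by $(C\kappa^{1/2}\cI+C_\kappa\eta^2)/t_k$. This proves \eqref{loop1}.

\pfstep{Step 4: Traces on spheres}
Take $M=1$ again, and call $\{|u|\sim U\}$ a shell. In $L^2(dt\,dx)$ on a shell,
\begin{equation}\label{shell}
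\|\ha\|+\|\sigma\|\ls\eta U^{1/2},\qquad\|\hs\|\ls\eta,\qquad\|\hua\|\ls\eta U^{-1/2}.
\end{equation}
Denote by $\|\cdot\|_p$ the $L^p$ norm on a sphere of constant $(t,r)$. Sobolev's inequality gives $\|\alpha\|_6\ls\|\ha\|_2$, and likewise for the other components. For $X=L$ or $\partial_r$, H\"older's inequality gives
\[
|X\|f\|_3^2|\ls(\|D_Xf\|_2+\|f\|_2)\|f\|_6 .
\]
We claim that, for $U\ll1$,
\begin{equation}\label{traces}
\|\alpha\|_3\ls\eta,\quad\|\sigma\|_3\ls\eta U^{-1/4},\quad U\|\ua\|_3\ls\eta,\quad U\|\ua\|_2\ls(\eps\eta)^{1/2},
\end{equation}
\begin{equation}\label{trace2}
\int_{|u|\sim U}\sup_v\|\ua\|_3\,du\ls\eta U^{1/4}.
\end{equation}
The last two bounds in \eqref{traces} follow by integrating across the shell on $\Sigma_t$, using \eqref{null2} and \eqref{low}. They hold for $U\sim1$ as well.

For the other bounds we integrate along $C_u$ from $v\sim\frac14$, averaging over the starting point. If the cone first meets $t=t_0$, we start there and use \eqref{conedata}. On $C_u$, the $L^2$ norms of $\ha$, $D_L\alpha$ and $D_L\sigma$ are $O(\eta)$, and that of $\hs$ is $O(\eta U^{-1/2})$. This gives the first two bounds in \eqref{traces}. By \eqref{null1} and \eqref{shell}, $\int\sup_v\|\ua\|_3^2\,du\ls\eta^2U^{-1/2}$. The Cauchy--Schwarz inequality then gives \eqref{trace2}.

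\pfstep{Step 5: The multiplier}
Return to the original units and fix $M$. Let $T[G]$ be the tensor \eqref{ym} formed from $G$. We contract it with
\[
X=\varpi\,(rL+\kappa|u|\partial_t),\qquad\varpi=(1-\chi_{\kappa t})(1+v/M)^{-4},
\]
and integrate over the region below a slice $\Sigma_t$ and outside a cone $C_u$. The boundary terms on $\Sigma_t$ and $C_u$ are those in $\cN$. With $\mathcal L=\frac12\la G^{\mu\nu},G_{\mu\nu}\ra$, the bulk terms are
\[
T[G]^{\mu\nu}\nabla_\mu(rL)_\nu=|\alpha(G)|^2+|\sigma(G)|^2-\mathcal L,\quad
T[G]^{\mu\nu}\nabla_\mu(|u|\partial_t)_\nu=\mp(|\alpha(G)|^2+|\sigma(G)|^2).
\]
Apart from $\mathcal L$, their combination is positive. The derivative of $(1+v/M)^{-4}$ has a favorable sign. The data contribute $O(\eta^3M)$.

Where $\nabla\chi_{\kappa t}\neq0$ we have $|rL+\kappa|u|\partial_t|\le C\kappa t$ and $|Z|\le Ct$. So this cutoff costs $\iint Ct^2|DF|^2+C_\kappa|F|^2$ over $r\sim\kappa t$. By the last part of Lemma~\ref{l:ell} and the $LE$ bound, the cost on a dyadic piece $v\sim M'$ is at most $(C\kappa\cI^2+C_\kappa\eps^2)M'$. Here and below, the errors on such pieces are summed against the weight $(1+M'/M)^{-4}$, which replaces $M'$ by $M$. To prove \eqref{loop2} it remains to show that $\iint\varpi\mathcal L$ and the cubic terms contribute $O(\eta^3)$ on each piece, after rescaling to $M'=1$.

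Let $\sa$ be the angular part of $a$. For our fields $Z$,
\begin{equation}\label{acomp}
|a_L|\ls|\alpha|+|u||\sigma|,\qquad|\sa|\ls|\alpha|+|\sigma|+|u||\ua|,\qquad|a_{\uL}|\ls|\sigma|+|\ua| .
\end{equation}
By \eqref{G}, $\mathcal L=\nabla^\mu J_\mu+\la a^\nu,[a^\mu,F_{\mu\nu}]\ra$, where $J_\mu=\la G_{\mu\nu},a^\nu\ra$. Integrating over a sphere $\mathbb S$, and writing $h=\frac12\int_{\mathbb S}|\sa|^2$, we have
\[
\int_{\mathbb S}\nabla^\mu J_\mu=-\tfrac12(\uL j_++Lj_-),\qquad j_+=\int_{\mathbb S}J_L+Lh,\qquad j_-=\int_{\mathbb S}J_{\uL}-\uL h .
\]
Now use $\alpha(G)=D_L\sa-\sD a_L+\sa/r$ and $\ua(G)=D_{\uL}\sa-\sD a_{\uL}-\sa/r$. The term $\la\sa,D_{\uL}\sa\ra$ cancels in $j_-$. We integrate by parts on $\mathbb S$ in $\la\sa,\sD a_{\uL}\ra$, and also in $\la G(L,\uL),a_L\ra$ when $Z$ is a rotation. This gives
\[
|j_+|\ls\int_{\mathbb S}(|\alpha|+|\sigma|+|u\ua|)(\ha+|u|\hs+|\sigma|+|u\ua|),\qquad
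|j_-|\ls\int_{\mathbb S}|F|(\ha+\hs+|u|\hua).
\]
By \eqref{low} and \eqref{traces}, the integral of $|j_+|+|j_-|$ over a slice, and that of $|j_+|$ over a cone, are $O((\eps\eta)^{1/2}\eta)=O(\eta^3)$. These bound the boundary terms of $\iint\varpi\nabla^\mu J_\mu$, and also the terms containing $\nabla\varpi$.

\pfstep{Step 6: The cubic terms}
Where $|u|\sim1$ they are bounded by $\int\|G\|_{L^2}\|F\|_{L^4}^2\,dt\ls\eta^3$. So consider a shell with $U\ll1$. Give each component a weight, equal to its number of $L$ indices minus its number of $\uL$ indices. The sources in \eqref{G} are a $1$-form and a $3$-form, so their components have weight $1$, $0$ or $-1$. By \eqref{acomp} these are bounded, respectively, by
\begin{align*}
S_+&=|\alpha|(|\alpha|+|\sigma|)+U(|\sigma|^2+|\alpha||\ua|),\\
S_0&=|\alpha||\ua|+|\sigma|(|\alpha|+|\sigma|)+U|\sigma||\ua|,\\
S_-&=(|\alpha|+|\sigma|)|\ua|+|\sigma|^2+U|\ua|^2 .
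\end{align*}
The multiplier is $O(1)L+O(U)\uL$. Hence all the cubic terms, including the one from $\mathcal L$, are bounded by
\begin{equation}\label{cubic}
(\ha+|\sigma|+U\hua)S_0+\hs(S_++US_-).
\end{equation}
On each sphere we use H\"older's inequality with exponents $2,3,6$.
\begin{itemize}
\item In $(\ha+|\sigma|)|\alpha||\ua|$ put $\ua$ in $L^3$. The bounds on $C_u$ and \eqref{trace2} give $\eta^3U^{1/4}$.
\item In $\hs|\alpha|(|\alpha|+|\sigma|)$ and $U\hua|\alpha||\ua|$ put $\alpha$ in $L^3$. The remaining factors are bounded by the energy on $\Sigma_t$, for all shells at once. This gives $\eta^3$.
\item In $U\hs|\alpha||\ua|$ and $U^2\hs|\ua|^2$ put $\alpha$, respectively $\ua$, in $L^3$. By \eqref{shell} this gives $\eta^3U^{1/2}$.
\item Every other term has a factor $\sigma$ coming from $S_\pm$ or $S_0$. Putting it in $L^3$ and using \eqref{shell}, we get $\eta^3U^{1/4}$.
\end{itemize}
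These bounds are summable over dyadic $U$. This proves \eqref{loop2}, and with it part (a).

\pfstep{Step 7: The second vertex}
First, the bound $\cN\ls\eta^{3/2}$ for the old vertex extends to all later times in the region $u\le0.95t^\flat$. Indeed, after time $t^\flat$ this region lies in $r\ge2\kappa t$, so Steps 4--6 need no further input from the interior.

Denote quantities for the new vertex by primes, and set $U_*=t^\flat/10$. We repeat the proof in the region $u'\ge-U_*$, multiplying $\varpi$ by the square of a cutoff $\vartheta(u'/U_*)$ which vanishes for $u'\le-2U_*$. The only new terms lie in the collar $-2U_*\le u'\le-U_*$. There $0.7t^\flat\le u\le0.95t^\flat$, so the old bounds are available.

Rescale a dyadic piece of the collar to $M=1$, so that it lies in a single shell, of size $U=U_*/M$. Set
\[
|F|_*^2=U^{-1}|\alpha|^2+|\sigma|^2+U|\ua|^2,\qquad\Gamma^2=U^{-1}\ha^2+\hs^2+U\hua^2 .
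\]
The two radial directions differ by $O(U)$, so $|\cdot|_*$ is comparable for the two vertices. Also $Z'=Z+O(U)\partial$, and $U|DF|_*\ls\Gamma$ by \eqref{null1} and \eqref{null2}. Hence $\Gamma'\ls\Gamma$. By the old estimate, $\|\Gamma\|_{L^2L^2}\ls\eta^{3/2}$ and $\||F|_*\|_3\ls\eta U^{-1/2}$.

The derivative of $\vartheta$ produces $\iint\Gamma^2\ls\eta^3$. It also produces $U^{-1}\iint|j_+'|\ls\eps\eta$, by \eqref{low}. The terms \eqref{cubic} are bounded by $(U^{1/2}\Gamma+|\sigma'|)|F|_*^2$, whose integral is $O(\eta^3)$. The terms $j_\pm'$ on the top slice are absorbed into the weighted energy by the Cauchy--Schwarz inequality. So \eqref{loop1} and \eqref{loop2} hold for the new vertex.
\end{proof}

\section{Collapse, and proof of the Trichotomy Theorem}\label{s:tri}

\subsection{The fast regime}
Recall that $\zeta=1/q$. In the \emph{fast regime} we take steps of length $\rho_k=|\zeta_k|/10$, where $\zeta_k=\zeta(t_k)$. We stop at the first step with $\Re\zeta_k\ge0.9|\zeta_k|$, and call this a \emph{bounce}. The parameter $\beta_k=10|q|\lambda$ is $O(\eps)$, and by Proposition~\ref{p:geo}
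\begin{equation}\label{zeta}
\zeta_{k+1}=\zeta_k+(t_{k+1}-t_k)+o(\rho_k),\qquad\beta_{k+1}=(1+o(1))\beta_k .
\end{equation}

\begin{proposition}\label{p:fast}
Suppose that a fast regime starts at $t_0$. Let $r_0=100|\zeta_0|$, and assume $\|\phi(t_0)\|_{H^1(B_{200r_0})}\ls\eta^{3/2}/r_0$. Then the regime lasts at most time $5|\zeta_0|$, its steps are controlled, and on the $k$-th step
\begin{equation}\label{fast1}
\|\phi\|_{L^\infty H^1(B_{24r_0})}\ls\eta^{3/2}/\rho_k .
\end{equation}
Either it ends in a bounce, or the solution blows up at a time $T$. In the second case, with $\tau=T-t$,
\begin{equation}\label{fast2}
\zeta=-(1+o(1))\tau,\qquad\lambda=\tau^{1+o(1)}\ \text{as }t\to T,
\end{equation}
and from some step $t_*$ on,
\begin{equation}\label{fast3}
\|\phi\|_{H^1(B_{24r_0})}+1/r_0\ls\lambda/\tau^2 .
\end{equation}
The constant in \eqref{fast3} is universal, and the same $t_*$ serves for all nearby solutions which blow up in this regime.
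\end{proposition}

\begin{proof}
Fix a small $\theta_0>0$. As long as $\Re\zeta_k<0$ and $|\Im\zeta_k|\le\theta_0|\zeta_k|$, \eqref{zeta} gives $\rho_{k+1}\le0.96\rho_k$. Once this fails, \eqref{zeta} forces a bounce within a number of steps depending only on $\theta_0$. The total duration is at most $5|\zeta_0|$. If there is no bounce, then $\lambda\to0$ in finite time. As $\theta_0$ is arbitrary, \eqref{fast2} follows.

It remains to control the steps, which we do by a bootstrap with $R_*=3r_0$. By Lemmas~\ref{l:ell} and~\ref{l:ext}, the $H^1$ norm of $F$ on $r_0\le|x-x(t_0)|\le25r_0$ is $O(\eta^{3/2}/r_0)$ throughout. Let $\psi=\chi\phi$, where $\chi=\chi_{r_0}(x-x(t_0))$. Let $N_k^2$ be the energy of $\psi$ for the multiplier $V$ at time $t_k$, and let $\bar N^2$ be its supremum over the step. In units where $\lambda(t_k)=1$, \eqref{led} and \eqref{source} give
\begin{equation}\label{fastLE}
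\|\psi\|_{LE}\ls\bar N+\bar p^2\rho^{1/2}+\eta^{3/2}/r_0 .
\end{equation}

We cannot lose a constant in each step, so for $\bar N$ we use the plain energy identity. In it we write $\la D_V\psi,\chi E*E\ra$ as a time derivative, plus terms which are bounded as in \eqref{Eterm} because $D_VE=-2d^*\phi$. The boundary terms are at most $\|\psi\|_{L^4}\|E\|_{L^{8/3}(B_{R_*})}^2\ls\bar N(\bar p^2+\eps N)$, by \eqref{ell1}. Thus
\[
\bar N^2\le N_k^2+o(1)\bar N^2+C\bar p\,\|\psi\|_{LE}^2+C\bar N(\bar p^2+\eta^{3/2}/r_0).
\]
The change of frame at the next good time alters the norm by $o(1)\bar N+O(\beta^2+\eta^{3/2}/r_0)$. Using \eqref{fastLE} and $\bar p\ls\beta^{7/8}$, we find that $x_k=\rho_kN_k$ obeys
\begin{equation}\label{rec}
x_{k+1}\le\frac{\rho_{k+1}}{\rho_k}\Big((1+o(1))x_k+C\beta_k^{11/16}+C\eta^{3/2}\frac{\rho_k}{r_0}\Big).
\end{equation}
The same bound, without the first factor, holds for $\rho_k\bar N$. The ratio $\rho_{k+1}/\rho_k$ is at most $0.96$ except in boundedly many steps. So $x_k\ls\eta^{3/2}$. With \eqref{fastLE}, this closes the bootstrap and proves \eqref{fast1}.

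Suppose that there is no bounce. Then $\rho_k$ decays geometrically, while $\beta_k$ varies slowly. So \eqref{rec} gives $x_k\ls\beta_k^{11/16}$ for large $k$. From then on all times are good, and $\bar p\ls\beta$ by \eqref{geo1}. The exponent $11/16$ in \eqref{rec} then improves to $1$, and eventually $x_k+\rho_k/r_0\ls\beta_k$. This is \eqref{fast3}. Once it holds at one step it is propagated by \eqref{rec}, which gives the last assertion.
\end{proof}

\subsection{Proof of Theorem~\ref{t:tri}}
Translate time so that the data are given at $t_0=1/\eps$. Since $\eps_0\ll\eps$, a slow regime starts there and \eqref{conedata} holds. We follow it as long as $|q|t<K$ at the starting times of the steps. There are two scenarios.

\medskip
{\em (i) The slow regime continues forever.} Then $\lambda$ is bounded below on bounded intervals, so the solution is global. Fix $\theta_0\ll\delta$. If $|q|t\le\theta_0$ at every step, then \eqref{geo1} gives alternative (c).

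Otherwise $|\zeta|\le t/\theta_0$ at some step. By \eqref{geo2}, the difference $\zeta-t$ changes by $o(t)$ in each step, while $t$ grows by a fixed factor. So after boundedly many steps
\begin{equation}\label{expand}
|\zeta-t|\le t/2 .
\end{equation}
For the same reason \eqref{expand} persists, and improves to $\zeta=(1+o(1))t$. Note that \eqref{expand} implies $|q|t\le2$, so by itself it guarantees that the slow regime never ends. By \eqref{geo1} we obtain alternative (b).

\medskip
{\em (ii) We have $|q|t\ge K$ at a first step $t^\flat$.} There we start a fast regime. It has $|\zeta_0|\sim t^\flat/K$, so \eqref{coneout} supplies the hypothesis of Proposition~\ref{p:fast}. If there is no bounce, we obtain alternative (a).

Suppose that a bounce occurs at $t_k$. Take the new vertex $(t_k-|\zeta_k|,x(t_k))$. Relative to it, a slow regime starts at time $|\zeta_k|$, and \eqref{expand} holds. We check \eqref{conedata} at time $t_k$, in three ranges of $R$.
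\begin{itemize}
\item For $R\ls|\zeta_k|$ it follows from \eqref{fast1} and \eqref{ell1}. So does the bound for $\phi$.
\item For $|\zeta_k|\ll R\le r_0$, choose an earlier step $j$ with $\rho_j\sim R$ and $t_k-t_j\le R/2$. Apply \eqref{fast1} and \eqref{ell1} at time $t_j$, and then Lemma~\ref{l:ext}.
\item For $r_0\le R\le t^\flat/8$, apply \eqref{coneout} at time $t^\flat$, and then Lemma~\ref{l:ext}.
\end{itemize}
Now Proposition~\ref{p:cone}(b) applies. By \eqref{expand} the new slow regime never ends. The solution is global and satisfies (b).

\medskip
Finally, the conditions for starting a step and for changing regime are only needed with room to spare. So nearby solutions may be given the same first finitely many steps. Since alternative (b) is decided by \eqref{expand} at a single step, it is an open condition. \qed

\begin{remark}\label{r:equiv}
The data $(Q,\eps_1\iota_xF_Q)$, with $0<\eps_1\ll\eps_0$, have $\phi=D\phi=0$ and $q=-\eps_1$. So they, and all nearby equivariant data, start a fast regime at once. For equivariant solutions the angular momentum vanishes, which forces $\Im\zeta_k=o(|\zeta_k|)$ for all $k$. By \eqref{zeta} there is then no bounce, and the solution blows up.
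\end{remark}

\section{The linearized flow along a collapse}\label{s:lin}

Let $A$ collapse at $(T,X)$, and let $t_*$ be as in \eqref{fast3}. We work for $t\ge t_*$ in the backward cone of $(T,X)$, whose slices we now call $\Sigma_t$. Set $\tau=T-t$ and $\beta=\lambda/\tau$. In units where $\lambda=1$, Lemma~\ref{l:ell} gives, for $r\ls\tau$,
\begin{equation}\label{bg}
\|E\|_{H^1(\cA_r)}\ls\beta r^{-7/4}+g(r),\qquad\|B\|_{H^1(\cA_r)}\ls r^{-11/4}+g(r),\qquad\|g\|_{\ell^2}\ls\beta^2 .
\end{equation}
By \eqref{geo2} and \eqref{fast2}, $E=\beta\iota_yF_Q+o(\beta)$ in $H^1$ on each fixed ball.

In the frame of the current step, consider eight Killing fields $Z_i$. They are $V$, the four spatial translations, and the three anti-self-dual rotations. We give them the weights $\mu_i=\beta$, $1$ and $\lambda$, respectively. The forms $b_i=\iota_{Z_i}F$ solve the linearized equation. On fixed balls, the spatial parts of $b_i/\mu_i$ are $o(1)$-close in $H^1$ to an orthogonal basis of the kernel \eqref{Y}. By \eqref{first}, $\cD b_i=O(|Z_i||D\phi|+|\partial Z_i||\phi|)$. So \eqref{bg} gives, for $\lambda=1$,
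\begin{gather}
\|b_i\|_{L^2(\cA_r)}\ls\mu_i(r^{-3/4}+\beta r),\qquad\|b_i\|_{H^1(\Sigma_t)}\ls\mu_i,\label{b1}\\
\|D_Vb_i\|_{L^2}+\|\bar\cD b_i\|_{L^2}+\|b_i(V)\|_{H^1}+\|b_i\|_{H^1(|y|\ge\tau/8)}\ls\beta\mu_i .\label{b2}
\end{gather}

Fix a large $\Lambda$ and put $\delta=1/\Lambda$ in this section and the next. Let $\chi_*$ be a logarithmic cutoff, equal to $1$ for $|y|\le e^{-2\Lambda}\tau$ and to $0$ for $|y|\ge e^{-\Lambda}\tau$, with $|\nabla\chi_*|\ls\delta/|y|$. For a linearized solution $a$, let $\cP_i(a)$ be the corresponding variation of the flux of $T(\chi_*Z_i,\cdot)$ through $\Sigma_t$. It is gauge invariant. The three rotational components form a vector $\cP_\Omega(a)\in\R^3$, the variation of the angular momentum of the instanton.

\begin{proposition}\label{p:lin}
There is a three dimensional space $\mathcal E$ of smooth $1$-forms $e$ such that $(A,E+e)(t_*)\in\mathcal X$, with the following property. Let $a$ be the linearized solution in the Lorenz gauge with data $(0,e)$ at $t_*$. For each $t\in[t_*,T)$ there are coefficients $c_i(t)$, linear in $e$, such that $a^t=a-\sum c_i(t)b_i$ satisfies
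\begin{equation}\label{linout}
\|a^t\|_{H^1(\Sigma_t)}\le C_0J(t),\qquad
J(t):=\frac{|\cP_\Omega(a^t)|}{\lambda}\gtrsim\Big(\frac{T-t_*}{T-t}\Big)^{0.9}\|e\|_{L^2}.
\end{equation}
The constant $C_0$ does not depend on $\Lambda$. The same bounds hold uniformly along all collapsing solutions obtained by adding a small element of $\mathcal E$ to $E(t_*)$.
\end{proposition}

\begin{proof}
We fix a large $R$ first, then $\Lambda$, and then $\eps$. Local estimates are written in units where $\lambda\sim1$.

\pfstep{Step 1: Decomposition and energy}
In the gauge $D^\mu a_\mu=0$, the linearized equation is
\[
\mathbf La_\nu:=\Box a_\nu+2[a^\mu,F_{\mu\nu}]=0 .
\]
We have $\mathbf Lb_i=0$ for translations, and $\mathbf Lb_i=O(|D\phi|)$ for our rotations. Choose $c(t)$ so that, at time $t$, the spatial part of $a^t$ is orthogonal to each $\chi_{R}b_i$. When $a^t$ is regarded as a spacetime field, $c(t)$ is frozen. Thus $a^t$ is always an exact linearized solution. Set
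\[
m=\|a^t\|_{H^1(\Sigma_t)},\quad P=\max_{\text{translations}}\frac{|\cP_i(a^t)|}{\mu_i},\quad
W=\beta\max_{\text{rotations}}|c_i|,\quad\nu=\max_i\mu_i|\dot c_i| .
\]
Then $\|\mathbf La^t\|_{L^2}\ls W/\tau$ by \eqref{fast3}.

Let $\cH$ be the sum of the energies on $\Sigma_t$, for the multiplier $V$, of the five functions $|y|^{3/2}a_\nu$ (as in Section~\ref{s:led}), plus the potential term $-2\int\chi_{\tau/4}\la[a_j,B^+_{jk}],a_k\ra$. Its flux through the lateral boundary of the cone is nonnegative. Up to a factor $1+O(\eps^2)$ on $|D_Va|^2$, the first part of $\cH$ is $\int|D_Va|^2+|\bar Da|^2$ plus a positive boundary term. It is comparable to $\|a\|_{H^1}^2$. By \eqref{weitz} and \eqref{b2}, the associated bilinear form obeys
\begin{equation}\label{Hb}
|\cH(a,b_i)|\ls\beta\mu_i\|a\|_{H^1}.
\end{equation}

Subtract from $a^t$ a combination of the $b_i$ so that the remainder $a'$ is orthogonal to the forms $\chi_1b_i$. Then $\|a'\|_{H^1}^2\ls\cH(a')$. If not, a weak limit of normalized counterexamples would be a nonzero $\dot H^1$ element of the kernel of $\cD$ at $Q$, orthogonal to these forms. This is impossible, since such an element lies in $L^2$ (see the appendix). The kernel elements decay like $|y|^{-3}$, so $\|\chi_Rb_i\|_{L^{4/3}}\ls\mu_i\log R$. Hence the subtracted combination has norm $O(\log R)\|a'\|_{H^1}$. With \eqref{Hb} we obtain
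\begin{equation}\label{coer}
h\ls m\ls h\log R,\qquad h:=\cH(a^t)^{1/2}.
\end{equation}

\pfstep{Step 2: The charges}
Let $\xi=\chi_*Z_i$, let $\delta F$ be the variation of the curvature, and let $\mathbf n=V+O(\eps)$ be the normal of $\Sigma_t$. Varying \eqref{ym} gives
\[
\delta T^\mu{}_\nu\xi^\nu=2\chi_*\la\delta F^{\mu\gamma},b_{i\gamma}\ra+2\la\xi^\nu F^{\mu\gamma}+\xi^\mu F^{\gamma\nu}+\xi^\gamma F^{\nu\mu},D_\nu a_\gamma\ra .
\]
The tensor in the last bracket is totally antisymmetric, so we may integrate by parts on $\Sigma_t$. Writing $\mathcal L_{Z_i}$ for the covariant Lie derivative, we get, up to an overall sign,
\[
\cP_i(a)=2\int\chi_*\mathbf n_\mu\big(\la\delta F^{\mu\gamma},b_{i\gamma}\ra-\la\mathcal L_{Z_i}F^{\mu\gamma},a_\gamma\ra\big)+O\Big(\int|\nabla\chi_*||Z_i||F||a|\Big).
\]
By \eqref{bg}, both $\chi_*\iota_{\mathbf n}\mathcal L_{Z_i}F$ and $|\nabla\chi_*||Z_i||F|$ are $O(\delta\mu_i)$ in $L^{4/3}$. By \eqref{b1}, we may replace $\chi_*$ by $\chi_R$ in the first term. Next, $\delta F(V,\cdot)=D_Va-Da(V)$, and the term $Da(V)$ can be integrated by parts using \eqref{b2}. The result is
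\begin{equation}\label{Papprox}
\cP_i(a)=\pm2\la D_Va,\chi_Rb_i\ra+O\big((R^{-3/4}+\delta)\mu_i\|a\|_{H^1}\big).
\end{equation}
In particular $J+P\ls m$. Differentiating the orthogonality conditions and using \eqref{b2}, we find
\begin{equation}\label{nu}
\nu\ls J+P+(R^{-3/4}+\delta)m .
\end{equation}

We claim that the charges are almost conserved:
\begin{equation}\label{Pcons}
\Big|\frac d{dt}\cP_i(a^t)\Big|\ls\delta\mu_i\,m/\tau .
\end{equation}
The derivative equals $\pm\int\delta T^{\mu\nu}\nabla_\mu\xi_\nu-\sum_j\dot c_j\cP_i(b_j)$. Since $Z_i$ is Killing, the integral is supported where $\nabla\chi_*\ne0$. There $|Z_i|\beta\ls\mu_i$ and $\|F/|y|\|_{L^2}\ls\beta/\tau$, by \eqref{bg}. So the integral is acceptable.

The variation of $T$ along $b_j$ is its Lie derivative along $Z_j$. Hence $\cP_i(b_j)$ equals, up to sign, the flux of $T(\chi_*[Z_j,Z_i],\cdot)$, plus terms bounded by $\int|\nabla\chi_*||Z_i||Z_j||F|^2\ls\delta\mu_i\mu_j/\tau$. The commutator is nonzero in two cases. For two rotations the flux is an angular momentum of $A$. For a rotation and a spatial translation it is a linear momentum. As $\Im q=o(1/\tau)$ and $w=o(\beta)$, \eqref{bg} shows that these are $O(\delta\lambda\beta)$ and $O(\delta\beta)$, respectively. In all cases
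\begin{equation}\label{Pb}
|\cP_i(b_j)|\ls\delta\mu_i\mu_j/\tau .
\end{equation}
Since $\nu\ls m$, this proves \eqref{Pcons}.

\pfstep{Step 3: The energy inequality}
The energy identity for $\mathbf L$, together with \eqref{Hb}, gives
\[
\frac d{dt}h^2\ls\frac{(\nu+W+\beta m)m}\tau+\int(|E|+|\phi|)|a^t||Da^t|+|DE||a^t|^2 .
\]
By \eqref{bg} and the local approximation of $E$, the field $\tau E$ is within $\delta$, in $H^1$, of a bounded field with bounded derivative supported in a fixed ball $B_{R'}$. So the integral is at most $\tau^{-1}m\,(C\delta m+C_\delta\|a^t\|_{L^2(B_{R'})})$.

The last norm is small on average. Precisely, for each $\delta'>0$ there is $M$ such that, for small $\eps$, on every interval of length $M$ inside a step,
\begin{equation}\label{avg}
\frac1M\int\|a^t\|_{L^2(B_{R'})}\,dt\le\delta'\sup(m+W).
\end{equation}
Suppose that \eqref{avg} fails along a sequence $\eps\to0$. Normalize the supremum to $1$, and let the interval be $[0,M]$. Use the gauge of Lemma~\ref{l:close} at time $0$, extended by $A(V)=0$. The connections converge locally to a static instanton. As $\nu\ls1$, the fields $a^0$ are bounded in $H^1$. They converge weakly, and strongly in $C_tL^2_{loc}$. The limit has a time component $a_0$ and a spatial part $a$, which solve
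\[
\Box a_0=0,\qquad\partial_t^2a+\cD^*\cD a=0 .
\]
By \eqref{b2}, the norms $\|a_0\|_{H^1}$, $\|\partial_ta\|_{L^2}$ and $\|\cD a\|_{L^2}$ are $O(1)$, independently of $M$.

By \eqref{weitz}, the field $\psi=(\cD\cD^*)^{-1}\cD\partial_ta$ is a solution of $\Box\psi=0$ with bounded energy, and $\partial_t\psi=-\cD a$. Proposition~\ref{p:led} shows that the averages of $\|a_0\|_{L^2(B_{R'})}$ and of $\|\cD a\|_{L^2(B_{R''})}$ are $O(M^{-1/2})$, for any fixed $R''$. The spatial part of the limit of $a^t$ differs from $a$ by a kernel element, and it satisfies the orthogonality conditions. By compactness, its $L^2(B_{R'})$ norm is at most $\frac{\delta'}2+C\|\cD a\|_{L^2(B_{R''})}$ for a suitable $R''$. For large $M$ this is a contradiction.

\pfstep{Step 4: Changes of frame}
At the end of a step, the translations $Z_i$ are replaced by combinations of themselves. The rotations change by translations of size $o(\lambda)$ and by boosts of size $o(\beta)$, up to terms of second order. By \eqref{bg}, a boost $Z$ centered at the current point has $\|\iota_ZF\|_{H^1(\Sigma_t)}\ls1$, and the variation of its charge is $O(\lambda m)$. Thus, apart from multiples of the $b_i$, the field $a^t$ changes by $o(W)$ in $H^1$. Restoring orthogonality changes $c_i$ by $O((m+W)/\mu_i)$. By \eqref{Hb} and \eqref{Pb}, the quantities $h,J,P,W$ all jump by $o(1)(m+W)$.

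\pfstep{Step 5: An invariant cone}
Consider an interval on which $\tau$ is halved. It meets boundedly many steps. On it $\lambda$ is halved and $\beta$ is constant, up to factors $1+o(1)$. Let the subscripts $0$, $1$ and $*$ denote the initial value, the final value and the supremum. Steps 1--4, with $R$ large and then $\delta$ small, give
\begin{align*}
|J_1-2J_0|+(P_*-P_0)+(J_*-2J_0)_+&\le C_R\delta\,(h_*+W_*),\\
W_*&\le1.1W_0+C(J_*+P_*)+R^{-1/2}h_*,\\
h_*&\le1.1h_0+C\log R\,(J_*+P_*+W_*).
\end{align*}
In the second line we used $|\dot W|\ls\nu/\tau$, up to the slow variation of $\beta$. Choose a large universal $C_1$, and let $C_2$ be a large multiple of $C_1\log R$. If $R$ is large and $\delta$ is small in terms of $R$, the conditions
\begin{equation}\label{conecond}
P\le J,\qquad W\le C_1J,\qquad h\le C_2J
\end{equation}
pass from the start of the interval to its end, and $J_1\ge1.9J_0$. Inside the interval $J\ge J_0/2$ and $h\ls C_2J_0$. Since $1.9>2^{0.9}$, this proves \eqref{linout}, provided that \eqref{conecond} holds at $t_*$ with $J\sim\|e\|_{L^2}$.

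\pfstep{Step 6: The initial data}
Let $e^0$ be a linear combination of the three rotational forms $\chi_Rb_i$ at time $t_*$. Set $e=e^0-d(d^*d)^{-1}d^*e^0$, where now $d$ refers to the original slice and its metric. Then $e$ obeys the constraint. The potential $(d^*d)^{-1}d^*e^0$ is $O(|x|^{-2})$ by Kato's inequality, and interior estimates place $e$ in the weighted spaces defining $\mathcal X$. Moreover,
\[
\|e-e^0\|_{L^2}\ls\|d^*e^0\|_{L^{4/3}}\ls(R^{-3/4}+o(1))\|e^0\|_{L^2}.
\]
At $t_*$ we have $c=0$, $W=0$ and $h\sim\|e\|_{L^2}$. By \eqref{Papprox}, $J\sim\|e\|_{L^2}$ and $P\ll J$. So \eqref{conecond} holds, with room to spare, for $A$ and for nearby solutions.
\end{proof}

\section{Proof of the Generic Regularity Theorem}\label{s:gen}

It suffices to prove the last sentence of Theorem~\ref{t:gen}. Indeed, expansion is an open condition. So every nonempty open subset of $\mathcal U$ then contains a nonempty open set on which the solution is global forward in time. Time reversal preserves $\mathcal U$, and we intersect the two resulting open dense sets.

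Let $A$ collapse, and take $t_*$ and $\mathcal E$ from Proposition~\ref{p:lin}. For $s\in\mathcal E$, let $A_s$ be the solution with data $(A,E+s)$ at time $t_*$. For small $s$ it extends back to the initial time, and its initial data converge in $\mathcal X$ to those of $A$ as $s\to0$. It enters the same fast regime as $A$. By Section~\ref{s:tri}, it either collapses in that regime, or bounces and expands. We argue by contradiction, and assume that $A_s$ collapses for all $|s|\le s_0$. The blow-up time is then continuous in $s$, by the bound on the duration in Proposition~\ref{p:fast}.

\pfstep{Step 1: An invariant functional}
Fix a large $R_1$, and let $\ell\ll\lambda(t_*)$. Let $\mathfrak g$ be a positively oriented inertial coordinate system, with spatial coordinates $y$. On its slice through the origin, define for the solution $A_s$
\begin{gather*}
\Theta=\Big(\int\chi_\ell T_{00}-m_*,\ \ \ell^{-1}\!\int\chi_\ell\,y\,T_{00},\ \ \int\chi_\ell T_{0j}\Big),\qquad
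\mathcal J=\ell^{-1}\!\int\chi_{R_1\ell}\,\Omega^kT_{0k}.
\end{gather*}
Here $\Omega$ is the rotation $y\mapsto iy$, and $m_*$ is the value of $\int\chi_\ell T_{00}$ for $Q_{0,\ell}$. Let $\mathfrak g$ have origin $(t,x)$, with $t\ge t_*$, and velocity $v$. Set
\[
\mathbf d=|\lambda_s(t)/\ell-1|+|x-x_s(t)|/\ell+|v| .
\]
For a small constant $c$, the set $\{|s|\le s_0,\ \mathbf d\le c\}$ is compact.

For an exact boosted instanton, $|\Theta|\sim\mathbf d$. Also $|\mathcal J|\le C_{R_1}\mathbf d^2$, because $\mathcal J$ vanishes when either the velocity or the displacement does. For $A_s$ these relations hold up to $o(1)$, by \eqref{bg} and \eqref{ell2}. Hence, for a large constant $C_3=C_3(R_1)$,
\[
\Phi(s,\mathfrak g):=\mathcal J-C_3|\Theta|^2-|s|^2/s_0^2\le-\mathbf d^2-|s|^2/s_0^2+o(1).
\]
Since $A$ passes through the scale $\ell$, the maximum of $\Phi$ is at least $-o(1)$. So it is attained at an interior point $(s,\mathfrak g)$, where $\mathbf d$ and $\Theta$ are $o(1)$.

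\pfstep{Step 2: The first variation}
Let $e\in\mathcal E$. Let $a$ and $a^t$ be given by Proposition~\ref{p:lin} for the solution $A_s$, at the time $t$ of the origin of $\mathfrak g$. The derivative of $\Phi$ in the direction $e$ vanishes. So do its derivatives with respect to $\mathfrak g$. The latter are exactly the variations of $\mathcal J-C_3|\Theta|^2$ along the forms $\iota_ZF$ with $Z$ Killing. We may therefore replace $a$ by $a^t$, and we obtain
\begin{equation}\label{variation}
\delta\mathcal J(a^t)=2C_3\Theta\cdot\delta\Theta(a^t)+O(|e|/s_0)=o(m)+O(|e|/s_0).
\end{equation}
Here we used the local energy estimate for $\mathbf L$ to pass from $\Sigma_t$ to the slice of $\mathfrak g$. On $B_{2R_1\ell}$ the two slices are $o(\ell)$ apart.

By the linearized conservation law, changing from one of these slices to the other alters $\delta\mathcal J$ by $o(m)$. By \eqref{bg}, replacing $\chi_{R_1\ell}$ by $\chi_*$ alters it by $O((R_1^{-3/4}+\delta)m)$. Thus, for a unit vector $\omega\in\R^3$ determined by the axes of $\mathfrak g$,
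\[
\delta\mathcal J(a^t)=\lambda^{-1}\omega\cdot\cP_\Omega(a^t)+O\big((R_1^{-3/4}+\delta)m\big).
\]
By \eqref{linout}, the linear map $e\mapsto\cP_\Omega(a^t)$ from $\mathcal E$ to $\R^3$ is invertible. Choose a unit vector $e$ whose image is a positive multiple of $\omega$. We have $m\le C_0J$, and we may take $R_1$ and $\Lambda$ large in terms of $C_0$. Then \eqref{variation} gives $J(t)\ls1/s_0$.

As $\ell\to0$, the time remaining until blow-up tends to zero, uniformly in $s$. So $J(t)\to\infty$ by \eqref{linout}. This contradiction proves Theorem~\ref{t:gen}. \qed

\appendix
\section{Tools for the elliptic analysis}\label{s:app}

\begin{proof}[Proof of Lemma~\ref{l:close}]
Take a sequence of connections with $\|B^-\|_{L^2}\to0$ and energy tending to $4\pi^2$. Translate and rescale so that the largest energy in a unit ball equals a small fixed constant, and is attained at the origin. In local Coulomb gauges,
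\[
\partial^jA_j=0,\qquad(\partial\wedge A)^-=B^--(A*A)^-
\]
is an elliptic system with small coefficients. So a subsequence converges strongly in $H^1_{loc}$ after patching the gauges; compare \cite[Section~4.4]{DK}. The limit is self-dual and nonflat, with energy at most $4\pi^2$. It is therefore an instanton, and it carries all the energy. This proves the two bounds. The minimizing pair $(x,\lambda)$ is unique and continuous, because it is the nearest point projection on the smooth five dimensional family $\{|F_{Q_{x,\lambda}}|\}\subset L^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:ell}]
By \eqref{first}, on a slice we have the first order elliptic systems
\[
\bar\cD E=O(|D\phi|),\qquad\bar dB^+=O(|D\phi|+\eps|DE|),
\]
and the $V$ derivatives of $E$ and $B^+$ are given by the other equations. The Weitzenb\"ock formulas give the usual interior $H^1$ estimate on any region with small energy. This is the last assertion of the lemma.

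Let $G$ be $E$ or $B^+$, let $f$ be the corresponding right side, and set $h(r)=\|G\|_{H^1(\cA_r)}$. Put $\gamma=\frac74$ or $\frac{11}4$, respectively, and $\omega(s)=\min(s^{-3/4},s^\gamma)$. We claim that there is a large $M$ such that, if the energy in $\{r/M\le|y|\le2Mr\}$ is small enough,
\begin{equation}\label{three}
h(r)\le\tfrac12\max_{r/M\le r'\le Mr}\omega(r'/r)h(r')+C\max_{r/M\le r'\le Mr}\|f\|_{L^2(\cA_{r'})}.
\end{equation}
Suppose not. Normalize and pass to a limit in Coulomb gauges. We obtain a solution of the homogeneous flat system for which the first maximum is at most $1$ and $h(r)\ge\frac12$. Its components are harmonic. The homogeneous solutions of the flat system have degree at least $0$, or else at most $-3$ for $E$ and at most $-4$ for $B^+$. Expanding in these solutions gives $h(r)\ls M^{-1/4}$, which is a contradiction for large $M$.

By \eqref{tail}, \eqref{three} applies for all sufficiently large $r$. Since $\omega(s)\omega(s')\le\omega(ss')$, we can iterate it. At the inner end, $h\ls p+g(1)$ for $E$ if $R_0$ is large, and $h\ls1+g(1)$ for $B^+$. At the outer end, $h$ is bounded by $\eps/R_*$ plus the source. Treating $E$ first and then $B^+$, we obtain \eqref{ell1}. The same iteration shows that an $\dot H^1$ solution of $\cD a=0$ at $Q$ has $\|a\|_{L^2(\cA_r)}\ls r^{-3/4}$, and so lies in $L^2$.

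For the first bound in \eqref{ell2}, apply the interior estimate to $B^+-F_Q$ in the gauge of Lemma~\ref{l:close}. If the second bound fails, there is a sequence with $\eps\to0$, $p=1$ and $g(1)\to0$. By \eqref{ell1} and the interior estimate, the fields $E$ converge in $H^1_{loc}$ to an $L^2$ solution of $\cD E=0$ at an instanton. This limit has the form $-\iota_YF_Q$, which is a contradiction.
\end{proof}

\end{document}
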